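# The surface tension of random sorting networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the entropy per unit area of reduced words whose particles move with a prescribed distribution of speeds. It is the value of an explicit convex problem on a triangle. This gives the rate function for large deviations of a uniform random sorting network at speed $n^2$. It also gives the asymptotic number of reduced words of any sequence of permutations with a permuton limit. The associated nonlinear equation is solved by electrostatics: every smooth star-shaped solid of revolution gives a solution, and its free energy is a Newtonian capacity.

## 1 Introduction

A **reduced word** for $w\in S_n$ is a shortest sequence of swaps of neighbouring particles that produces $w$. We write $\ell(w)$ for its length and $R(w)$ for the number of such words. The reduced words of the reverse permutation are the **sorting networks**. They have length $N=\binom n2$, and Stanley [St] showed that there are
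$$N!\Big/\prod_{i=1}^{n-1}(2i-1)^{n-i}\tag{1.1}$$
of them.

Angel, Holroyd, Romik and Virág [AHRV] conjectured that the particles of a uniform sorting network follow sine curves. Dauvergne and Virág [DV] showed that particles have local speeds and used these to confine the limiting trajectories. Dauvergne [D] then proved the conjecture and showed that the local speeds have an arcsine law.

These results concern a typical network, and they rest on the bijection with staircase tableaux [EG]. Section 8 of [DV] asks how unlikely other behaviour is, and [D] asks about other permutations. Both questions depend on one quantity: the number of ways in which particles can pass each other when their speeds have a given distribution $\mu$. We compute this quantity for every $\mu$.

Put $\psi(v)=v\log(2+v)$, and let $\mathcal M$ be the set of laws on $\mathbb R$ with $\int\psi(|v|)\,d\mu<\infty$. Let $\mathcal T=\{\alpha,\beta\ge0,\ \alpha+\beta\le1\}$. Let $\mathcal F$ be the set of smooth functions $f$ on $\mathcal T$ that vanish on both axes and satisfy
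$$\alpha e^{f_{\alpha\alpha}}+\beta e^{f_{\beta\beta}}\le\alpha+\beta .\tag{1.2}$$
Set $f_0(\alpha,\beta)=-\int_0^\alpha\!\int_0^\beta\log(\alpha'+\beta')\,d\beta'd\alpha'$. For $\mu\in\mathcal M$, write $\rho(y)=\mu(y,\infty)$ and define the **surface tension**
$$\operatorname{ent}(\mu)=\inf_{f\in\mathcal F}\Big\{e^{f_{\alpha\beta}(0,0)}-\int_{\mathbb R}(f_0+f)\big(\rho(y),1-\rho(y)\big)\,dy\Big\}.\tag{1.3}$$
Taking $f=0$ shows that $\operatorname{ent}\le1$.

A **flow** is the law $P$ of an absolutely continuous path $Y:[0,1]\to[0,1]$ with three properties:

- each $Y(t)$ is uniform;
- $\mathbb E\int_0^1\psi(|Y'(t)|)\,dt<\infty$;
- the difference of two independent copies of $Y$ almost surely changes sign at most once.

Let $\mu_{t,x}$ be the law of $Y'(t)$ given $Y(t)=x$, and put
$$\operatorname{Ent}(P)=\int_0^1\!\!\int_0^1\operatorname{ent}(\mu_{t,x})\,dx\,dt .$$

Let $\mathbb D$ be the set of dyadic rationals in $[0,1]$, and let $\mathcal X$ be the compact space of probability measures on $[0,1]^{\mathbb D}$. Flows are elements of $\mathcal X$. Perform the swaps of a uniform sorting network at the order statistics of $N$ independent uniform times in $[0,1]$. Let $P_n\in\mathcal X$ be the empirical measure of the $n$ trajectories, with positions divided by $n$.

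**Theorem 1.1.** *The sequence $P_n$ satisfies a large deviation principle at speed $n^2$. Its rate function is*
$$I(P)=\tfrac34-\tfrac12\log2-\operatorname{Ent}(P)$$
*if $P$ is a flow with $Y(1)=1-Y(0)$, and $I(P)=\infty$ otherwise.*

We say that $w_n\in S_n$ converges to a permuton $\pi$ if the empirical law of the points $(a/n,w_n(a)/n)$ converges weakly to $\pi$.

**Theorem 1.2.** *If $w_n\to\pi$, then*
$$\frac1{n^2}\log\frac{n^{\ell(w_n)}R(w_n)}{\ell(w_n)!}\longrightarrow\max\big\{\operatorname{Ent}(P):P\text{ is a flow and }(Y(0),Y(1))\sim\pi\big\}.$$

### 1.1 Solids of revolution

The equality case of (1.2) can be linearized. Let $\Omega\subset\mathbb R^3$ be a bounded solid of revolution about the vertical axis. Assume that it contains $0$ and has a smooth boundary, on which the outer normal $\mathbf n$ satisfies $x\cdot\mathbf n>0$.

Let $H$ be the harmonic function in $\Omega$ with boundary values $1/|x|$. By the Kelvin transform, $H(0)$ is the Newtonian capacity of the image of $\mathbb R^3\setminus\Omega$ under inversion in the unit sphere. For $0<\rho<1$, let $r(\rho)$ be the radius of the horizontal circle on $\partial\Omega$ that bounds a northern cap of harmonic measure $\rho$, as seen from $0$.

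For $\mu\in\mathcal M$, let $j_\mu(\rho)$ be the integral over $[0,\rho]$ of the centred decreasing quantile function of $\mu$. This is the flux of the fastest fraction $\rho$ of the particles.

**Theorem 1.3.** *For every such solid and every $\mu\in\mathcal M$,*
$$\operatorname{ent}(\mu)\le H(0)+2\int_0^1j_\mu(\rho)\log\frac{r(\rho)}2\,d\rho .$$
*For each solid, equality holds for some compactly supported $\mu$.*

Let $\gamma=\frac12\mathbb E|V-V'|$, where $V,V'$ are independent with law $\mu$. This is the swap rate per site.

**Corollary 1.4.**

(i) *If $\mu$ is uniform on an interval, then $\operatorname{ent}(\mu)=\gamma(\frac16-\log\gamma)$.*

(ii) *If $\mu$ is an arcsine law, then $\operatorname{ent}(\mu)=\gamma(2-\log(2\pi\gamma))$.*

(iii) *Let $P$ be the flow given by the rank of the projection of a uniform point in a disk, as the disk makes a half turn at constant speed. Then $I(P)=\frac54-\frac12\log12\approx0.00755$.*

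Uniform speeds correspond to a ball. The arcsine law corresponds to a singular solid, whose inverted complement is a flat disk (Remark 6.1). The equilibrium charge of that disk is the Archimedean measure of [AHRV].

We do not prove that the maximizer in Theorem 1.2 is unique, and we do not settle the fluctuation conjectures of [DV].

### Related work

The passage from a local entropy to a variational principle follows the scheme of Cohn, Kenyon and Propp [CKP]. Our main contribution is the evaluation (1.3), which plays the role of the dimer surface tension of [CKP, KOS]. The case of two speeds amounts to Young tableaux and was treated by Sun [Su]. Large deviations for long, non-reduced words are governed by a different functional, the Dirichlet energy [KK]. Demazure products of permutons are studied in [De, PT].

The algebraic input is due to Lam [L1, L2], Lapointe and Morse [LM], and Berg, Bergeron, Thomas and Zabrocki [BBTZ]. The positive solutions of the recursion in Section 3 are minors of the totally positive Toeplitz matrices parametrized by Rietsch [Ri]. The closest earlier work is that of Lecouvey and Tarrago [LT]. For an affine symmetric group of fixed rank, they use Perron–Frobenius theory to describe the central measures and their drifts. We let the rank grow and transfer the result to $S_n$. Smoothing a convex difference scheme, as in Section 4, is an idea of Krylov [Kr].

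### Overview of the proofs and structure of the paper

Section 2 shows that the number of reduced words is continuous in the permutation and can be computed block by block. This defines upper and lower local entropies $\phi^\pm(\mu)$.

Section 3 puts $m$ particles of distinct speeds on a ring. The top eigenvalue of the transfer matrix is the corner value of a quadratic recursion on a triangle, and (1.2) is the continuum form of that recursion. Section 4 compares blocks with rings and proves that $\phi^\pm=\operatorname{ent}$.

Theorems 1.1 and 1.2 are proved in Section 5. Theorem 1.3 and Corollary 1.4 are proved in Section 6.

## 2 Preliminaries

We write $w(a)$ for the final position of particle $a$, and $d_a=w(a)-a$. The product $uv$ means first $u$, then $v$. It is *reduced* if the lengths add. For an interval $B$, let $w_B$ be the permutation of $B$ that orders the particles of $B$ as $w$ does. We use standard facts about the weak and Bruhat orders [BB]. In particular, a word whose product is above $u$ in either order contains a reduced word for $u$.

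A **timed word** of duration $T$ is a sequence of swaps together with increasing times in $(0,T)$. Lebesgue measure on the times gives a measure on timed words. The timed reduced words of $w$ have total measure
$$Z_T(w)=R(w)\,T^{\ell(w)}/\ell(w)!.$$
Let $\omega(x)=x\log(e/x)$ for $x\le1$, and $\omega(x)=1$ for $x\ge1$. This function is concave and nondecreasing.

**Lemma 2.1.** *Let $w\in S_n$.*

(i) *$Z_{T+T'}(w)=\sum Z_T(u)Z_{T'}(v)$, summed over reduced products $w=uv$. Also, $Z_T$ is multiplicative over permutations of disjoint intervals.*

(ii) *$Z_T(w)\ge(T/n)^{\ell(w)}$.*

(iii) *$Z_T(w)\le e^{nT}$, and $\log Z_T(w)\le CnT-\frac T4\sum_a\psi(|d_a|/T)$.*

(iv) *The timed words of length at most $\ell(w)+D$ that contain a reduced word for $w$ have measure at most $Z_T(w)\exp\big(nT\omega(D/nT)\big)$.*

*Proof.* Part (i) is immediate. Odd–even transposition sort gives a reduced word for $w$ made of $n$ layers of commuting swaps. Allotting time $T/n$ to each layer gives (ii).

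A timed word is determined by the times at which each particle moves right. In a reduced word for $w$, particle $a$ does so a fixed number $c_a\ge d_a^+$ of times. Hence
$$Z_T(w)\le\prod_aT^{c_a}/c_a!.$$
This bound and its mirror image give (iii). For (iv), the additional swaps have measure at most $\sum_{i\le D}(nT)^i/i!$. ∎

Let $h_w(k,x)=\#\{a\le k:w(a)>x\}$. The Bruhat order is the pointwise order on these functions. Convergence to a permuton is equivalent to uniform convergence of the rescaled $h_w$.

**Lemma 2.2.** *If $w,w'\in S_n$ and $\|h_w-h_{w'}\|_\infty\le\epsilon n$, then $n^{-2}|\log Z_n(w)-\log Z_n(w')|$ is bounded by a function of $\epsilon$ that tends to $0$ with $\epsilon$.*

*Proof.* Let $p=\|h_w-h_{w'}\|_\infty\le n/2$. The number of pairs $a<b$ with $u(a)>v(b)$ is a sum of $n$ values of $h_u$. Up to a constant, it is also a sum of $n$ values of $h_v$. So $|\ell(w)-\ell(w')|\le2pn$.

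Let $u$ send $a$ to $n+1-a$ when $a\le p$ or $a>n-p$, and fix all other $a$. Then $\ell(u)\le2pn$ and
$$h_u(k,y)\ge\min\{k,\ n-y,\ (k-y)^++p\}.$$
The Demazure product $w''$ of $u$ and $w$ is a reduced product $u'w$ with $\ell(u')\le\ell(u)$. By [T, Pf] it satisfies
$$h_{w''}(k,x)=\min_y\,[h_u(k,y)+h_w(y,x)].$$
We have $h_w(y,x)\ge h_w(k,x)-(k-y)^+$ and $h_w(y,x)\ge y-x$. Therefore $h_{w''}\ge\min\{k,\,n-x,\,h_w+p\}\ge h_{w'}$. Lemma 2.1 now gives
$$\epsilon^{2pn}(1-\epsilon)^{n^2/2}Z_n(w)\le Z_n(w'')\le Z_n(w')\,e^{n^2\omega(4\epsilon)}.$$
Exchanging $w$ and $w'$ finishes the proof. ∎

For a permuton $\pi$ and $\tau>0$, let $\Phi^+(\pi,\tau)$ and $\Phi^-(\pi,\tau)$ be the limsup and liminf of $n^{-2}\log Z_{\tau n}(w_n)$, where $w_n\to\pi$. By Lemma 2.2, they do not depend on the sequence and are continuous in $(\pi,\tau)$. By adding fixed points, we may compute them along any sequence of sizes with bounded gaps.

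For $K\ge2$ put
$$\chi_K(v)=v\min\Big(1,\frac{1+v}K\Big),\qquad\tilde\chi_K(v)=\chi_K(v)\log(K+v).$$
Both are at most $C\psi$, and both tend to $0$ locally uniformly as $K\to\infty$.

**Lemma 2.3.** *Let $w\in S_n$, $T\ge1$ and $K\ge2$. Each of the following inequalities holds for some partition of $\{1,\dots,n\}$ into intervals $B$ of length $L=\lceil KT\rceil$, the first and last possibly shorter:*
$$-\frac Cn\sum_a\tilde\chi_K\Big(\frac{|d_a|}T\Big)\le\frac{\log Z_T(w)-\sum_B\log Z_T(w_B)}{nT}\le\omega\Big(\frac Cn\sum_a\chi_K\Big(\frac{|d_a|}T\Big)\Big).$$

*Proof.* Take randomly shifted nested partitions $\mathcal P_0,\mathcal P_1,\dots$ of $\mathbb Z$ into intervals of lengths $2^jL$. Two sites at distance $\delta$ are separated by $\mathcal P_j$ with probability $\min(1,\delta/2^jL)$.

Let $w^{(j)}$ be the product of the $w_B$ over $B\in\mathcal P_j$. Its inversions are those of $w$ that $\mathcal P_j$ does not separate. So $w^{(j)}=w^{(j-1)}v_j$ is reduced, $v_j$ acts within the blocks of $\mathcal P_j$, and eventually $w^{(j)}=w$.

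Every inversion $(a,b)$ has $b-a\le2\max(|d_a|,|d_b|)$. Charge it to the particle with the larger displacement. Particle $a$ receives at most $4|d_a|$ inversions, each at distance at most $2|d_a|$. Thus
$$\mathbb E\big[\ell(w)-\ell(w^{(0)})\big]\le CT\sum_a\chi_K(|d_a|/T),$$
and Lemma 2.1(iv) gives the upper bound.

For the lower bound, allot time $(1-1/K)T$ to $w^{(0)}$ and time $2^{-j}T/K$ to $v_j$. By Lemma 2.1(i) and (ii),
$$\log Z_T(w)\ge\log Z_T(w^{(0)})-\frac{2\ell(w)}K-\sum_{j\ge1}\ell(v_j)\log(2\cdot4^jK^2).$$
An inversion at distance $\delta$ contributes at most $C\min(1,\delta/L)\log(K+\delta/T)$ to the expectation of the last sum. The same charging argument bounds both error terms. ∎

### 2.1 The entropy of a block

Let $\xi$ be uniform on $[0,K]$, and let $V\sim\mu$ be independent of it. Let $\pi_{\mu,K}$ be the permuton obtained from $(\xi,\xi+V)$ by replacing each coordinate by its rank. Define
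$$\phi_K^\pm(\mu)=K\,\Phi^\pm(\pi_{\mu,K},1/K).$$
This is the entropy per site and per unit time of a block of straight trajectories. For fixed $K$ it is bounded, weakly continuous in $\mu$, and invariant under translations of $\mu$.

**Lemma 2.4.** *For $\mu\in\mathcal M$, the limits $\phi^\pm(\mu)=\lim_{K\to\infty}\phi_K^\pm(\mu)$ exist. With $W=|V|+\mathbb E|V|$,*
$$-C\,\mathbb E\tilde\chi_K(W)\le\phi^\pm(\mu)-\phi_K^\pm(\mu)\le\omega\big(C\,\mathbb E\chi_K(W)\big).\tag{2.1}$$
*The functions $\phi^\pm$ are upper semicontinuous for the Wasserstein distance $W_1$. They are continuous along weakly convergent sequences for which $\psi(|V|)$ is uniformly integrable.*

*Proof.* Apply Lemma 2.3 to $w_n\to\pi_{\mu,K'}$ with $T=n/K'$. In units of $T$, the rank of $\xi+V$ differs from $\xi$ by at most $W$. All full blocks have the same size and converge to $\pi_{\mu,K}$. By Lemma 2.2, their values of $\log Z_T$ agree up to $o(n^2)$.

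This proves (2.1) with $\phi^\pm_{K'}$ in place of $\phi^\pm$, up to an error $O_K(1/K')$ from the two end blocks. Both bounds in (2.1) tend to $0$ as $K\to\infty$, so the limits exist. The last two claims follow from (2.1) and the continuity of $\phi_K^\pm$. ∎

## 3 Particles on a ring

Fix $m\ge3$. An *arrangement* puts one particle of each species $1,\dots,m$ on $\mathbb Z/m\mathbb Z$. A particle of species $i$ may swap with a right neighbour of species $j$ when $i<j$. A **history** is a timed sequence of such swaps. Its periodic lift to $\mathbb Z$ is reduced, since no two particles can swap twice. Let $X\in\mathbb Z^m$ be its vector of displacements.

Fix $\theta\in\mathbb R^m$ with sum $0$. For a function $F$ of the arrangement $\eta$, put
$$U_xF(\eta)=e^{\theta_i-\theta_j}F(\eta^x)$$
if the sites $x,x+1$ carry species $i<j$, and $U_xF(\eta)=0$ otherwise. Here $\eta^x$ is the arrangement after the swap.

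The matrix $U=\sum_xU_x$ is irreducible, since its moves are those of the multispecies exclusion process on a ring. Let $\Lambda(\theta)$ be its Perron eigenvalue and $\mathbf e$ its positive eigenvector. The entry $e^{TU}(\eta,\eta')$ is the integral of $e^{\theta\cdot X}$ over histories of duration $T$ from $\eta$ to $\eta'$.

The $U_x$ square to zero and satisfy the braid and commutation relations. So they represent the affine nilCoxeter algebra, and the following results apply. Call a partition *small* if it fits in an $a\times b$ rectangle with $a+b\le m$.

**Theorem 3.1** ([L1, L2, LM, BBTZ]). *There is a homomorphism from the ring of symmetric functions $\mathbb Z[h_1,\dots,h_{m-1}]$ to the affine nilCoxeter algebra that sends $h_1$ to the sum of the generators and has the following properties.*

(a) *For small $\lambda$, the Schur function $s_\lambda$ maps to a nonnegative combination of basis elements. So does $h_1s_\lambda-\sum s_{\lambda'}$, where the sum is over the small $\lambda'$ obtained by adding a box to $\lambda$.*

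(b) *With a suitable convention for rows and columns, the Schur function of the $a\times(m-a)$ rectangle maps to the sum of the basis elements $y_B$, over the $a$-element sets $B\subset\mathbb Z/m\mathbb Z$. Here $y_B$ moves the particles in $B$ right by $m-a$ and all other particles left by $a$.*

Part (a) combines the positivity of noncommutative $k$-Schur functions, the $k$-Pieri rule, and the fact that $k$-Schur functions of small partitions are Schur functions, for $k=m-1$. Part (b) is the main theorem of [BBTZ].

**Proposition 3.2.** *There are positive numbers $\Delta(a,b)$, for $a,b\ge0$ and $a+b\le m$, which equal $1$ on both axes and satisfy*
$$\Delta(a,b)^2=\Delta(a+1,b)\Delta(a-1,b)+\Delta(a,b+1)\Delta(a,b-1)\tag{3.1}$$
*for $a,b\ge1$ and $a+b<m$. Moreover*
$$\Delta(1,1)=\Lambda(\theta),\qquad\Delta(a,m-a)=e^{m(\theta_1+\dots+\theta_a)}.$$

*Proof.* The eigenvalue $\Lambda$ is simple, so $\mathbf e$ is an eigenvector of every matrix that commutes with $U$. In particular, $\mathbf e$ is invariant under rotations. Let $\Delta(a,b)$ be the eigenvalue on $\mathbf e$ of the Schur function of the $a\times b$ rectangle. Equation (3.1) is the Desnanot–Jacobi identity for the Jacobi–Trudi determinant.

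In $y_B$, every particle of $B$ overtakes every other species once. So the corresponding term vanishes at $\eta$ unless $B$ is the set of positions of the species $1,\dots,a$. That term rotates $\eta$, with weight
$$\exp\Big((m-a)\sum_{i\le a}\theta_i-a\sum_{i>a}\theta_i\Big)=e^{m(\theta_1+\dots+\theta_a)}.$$
This gives the boundary values. Finally, Theorem 3.1(a) gives $\Lambda^{a(m-a-b)}\Delta(a,b)\ge\Delta(a,m-a)>0$. ∎

Let $\mathsf H(a,b)$ be the product of the hook lengths of the $a\times b$ rectangle, and put $\Delta_0(a,b)=m^{ab}/\mathsf H(a,b)$. Then
$$\frac{\Delta_0(a+1,b)\Delta_0(a-1,b)}{\Delta_0(a,b)^2}=\frac a{a+b}.$$
For $a,b\ge1$ write $(\alpha,\beta)=(a/m,b/m)$, and define $g$ by
$$\Delta(a,b)=\Delta_0(a,b)\,e^{ab\,g(\alpha,\beta)}.$$
Put $o=(1/m,1/m)$, so that $\Lambda=me^{g(o)}$. Let
$$L_1^mg=m\big[(a+1)g(\alpha+\tfrac1m,\beta)+(a-1)g(\alpha-\tfrac1m,\beta)-2ag(\alpha,\beta)\big],$$
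and define $L_2^m$ symmetrically. With $\mathcal E(\beta,s)=(e^{\beta s}-1)/\beta$, equation (3.1) becomes
$$\mathcal E(\beta,L_1^mg)+\mathcal E(\alpha,L_2^mg)=0.\tag{3.2}$$
The function $\mathcal E(\beta,s)$ is increasing and convex in $s$, and it is at least $s$.

For smooth $g$ we have $L_i^mg=L_ig+O(m^{-2})$ uniformly, where $L_1g=(\alpha g)_{\alpha\alpha}$ and $L_2g=(\beta g)_{\beta\beta}$. Every $f\in\mathcal F$ has the form $f=\alpha\beta g$ with $g$ smooth. Then $f_{\alpha\beta}(0,0)=g(0,0)$, and (1.2) says that
$$\mathcal E(\beta,L_1g)+\mathcal E(\alpha,L_2g)\le0.\tag{3.3}$$

The operator $L^m=L_1^m+L_2^m$ generates a Markov chain that never visits the axes. We stop it on the **diagonal** $\alpha+\beta=1$. Both $L_i^m$ are symmetric for the weight $ab$.

**Lemma 3.3.** *Let $g$ be as above.*

(i) *If $\bar g$ satisfies (3.2) with $\le$ in place of $=$, and $\bar g\ge g$ on the diagonal, then $\bar g\ge g$. In particular, adding a constant to the diagonal values adds that constant to $g$.*

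(ii) *$L^mg\le0$. The average $g_{[k]}$ of $g$ over $a+b=k$, with weights $ab$, is nonincreasing in $k$.*

(iii) *$g\le g(o)+1+\log\frac1{\alpha\beta}$.*

*Proof.* (i) By the mean value theorem, $(c_1L_1^m+c_2L_2^m)(\bar g-g)\le0$ for some positive functions $c_1,c_2$. Apply the minimum principle.

(ii) The first claim follows from $\mathcal E(\beta,s)\ge s$. Summing it over $a+b=k$ with weights $ab$ gives
$$(k+2)(g_{[k+1]}-g_{[k]})\le(k-2)(g_{[k]}-g_{[k-1]}).$$
Now use induction from $k=2$.

(iii) Theorem 3.1(a) and the hook length formula give $\Lambda^{ab}\ge\Delta(a,b)\,(ab)!/\mathsf H(a,b)$. Use $\mathsf H(a,b)\le m^{ab}$ and $(ab)!\ge(ab/e)^{ab}$. ∎

For $\mu\in\mathcal M$, let $\nu_\mu$ be the image of the measure $\rho(y)(1-\rho(y))\,dy$ under $y\mapsto\rho(y)$. It is a measure on $(0,1)$ of total mass $\gamma$, and it determines $\mu$ up to translation. We regard it as a measure on the diagonal through $\rho\mapsto(\rho,1-\rho)$. With $\kappa=f_0/(\alpha\beta)$, which is continuous on the diagonal, (1.3) reads
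$$\operatorname{ent}(\mu)=\inf\Big\{e^{g(0,0)}-\int(\kappa+g)\,d\nu_\mu:\ g\text{ is smooth and satisfies (3.3)}\Big\}.\tag{3.4}$$

Let $v_1\ge\dots\ge v_m$ have sum $0$, and let $\mu_v$ be their empirical law. Then $\nu_v:=\nu_{\mu_v}$ gives mass $\frac am(1-\frac am)(v_a-v_{a+1})$ to the point $a/m$. Summation by parts and Proposition 3.2 give
$$\frac{\Lambda(\theta)-\theta\cdot v}m=e^{g(o)}-\int(\kappa_m+g)\,d\nu_v,\qquad\kappa_m=\frac{\log\Delta_0(a,b)}{ab}.\tag{3.5}$$
Comparing the sum of the logarithms of the hook lengths with an integral shows that $\kappa_m=\kappa+O(\log m/m)$ on the diagonal.

Let $\operatorname{ent}_m(v)$ be the infimum of (3.5) over $\theta$. Equivalently, it is the infimum over all diagonal values of $g$. Suppose that $v$ is strictly decreasing. Then $\nu_v$ charges every diagonal point, so Lemma 3.3(iii) shows that the infimum is attained. At the minimizer $\nabla\Lambda(\theta)=v$. Also, by Lemma 3.3(i), $e^{g(o)}$ equals the total mass $|\nu_v|$.

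## 4 Identifying the surface tension

**Theorem 4.1.** *For every $\mu\in\mathcal M$, $\phi^+(\mu)=\phi^-(\mu)=\operatorname{ent}(\mu)$.*

This follows from Lemmas 4.2 and 4.4 below.

**Lemma 4.2.** *$\phi^+(\mu)\le\operatorname{ent}(\mu)$.*

*Proof.* Fix a smooth $g$ satisfying (3.3). The corresponding expression in (3.4) is $W_1$-continuous in $\mu$. By Lemma 2.4, we may therefore assume that $\mu$ is the empirical law of rational numbers $u_1,\dots,u_p$ with sum $0$, all bounded by some $M\ge1$.

Choose $T$ with $Tu_i\in p\mathbb Z$ for all $i$. Let $y$ be the permutation of $\mathbb Z$ that moves each integer congruent to $i$ modulo $p$ by $Tu_i$. Fix $K>2M$ and put $m=p\lceil KT/p\rceil$. View $y$ as an $m$-periodic permutation, and number the $m$ particles of a period in order of decreasing speed. Let $v\in\mathbb R^m$ list their speeds, so that $\mu_v=\mu$.

Let $Z_T^\circ(y)$ be the measure of the $m$-periodic timed reduced words of $y$. Any $m$ such words concatenate to a history that returns to its initial arrangement, with $X=mTv$. The diagonal entries of $e^{mTU}$ are at most $e^{mT\Lambda}$. Hence
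$$\log Z_T^\circ(y)\le T\big(\Lambda(\theta)-\theta\cdot v\big)\quad\text{for all }\theta.\tag{4.1}$$

Let $w=y_{\{1,\dots,m\}}$. Extending $w$ periodically, we have a reduced product $y=wy'$. The factor $y'$ moves only sites within distance $MT$ of the boundary between two periods. Allot time $T/K$ to $y'$ and the rest to $w$. Since $\ell(w)\le4MmT$, Lemma 2.1(ii) gives
$$\log Z_T^\circ(y)\ge\log Z_T(w)-C_M\,mT\,\frac{\log K}K.\tag{4.2}$$

Now choose $\theta$ so that the solution $g_m$ of (3.2) agrees with $g$ on the diagonal. For $\delta>0$, the function $g+\delta(1-\alpha-\beta)$ satisfies (3.3) with a margin of order $\delta$. So for large $m$ it is a supersolution of (3.2). By Lemma 3.3(i), $\limsup g_m(o)\le g(0,0)$.

As $T\to\infty$ we have $w\to\pi_{\mu,K}$. Combining (3.5), (4.1) and (4.2) gives
$$\phi_K^+(\mu)\le e^{g(0,0)}-\int(\kappa+g)\,d\nu_\mu+C_M\frac{\log K}K.$$
Let $K\to\infty$ and take the infimum over $g$. ∎

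For the lower bound, we first open up the ring by gluing independent copies of it.

**Lemma 4.3.** *Let $v\in\mathbb R^m$ be strictly decreasing with sum $0$, and let $|v_i|\le M$, where $M\ge1$. Then*
$$\phi^-(\mu_v)\ge\operatorname{ent}_m(v)-C_M\frac{\log m}m.$$

*Proof.* Let $\theta$ be the minimizer. Consider the Markov chain with jump rates $U(\eta,\eta')\mathbf e(\eta')/\mathbf e(\eta)$. Its law has density $e^{\theta\cdot X-T\Lambda}\mathbf e(\eta_T)/\mathbf e(\eta_0)$ on histories, and under this law $X/T\to\nabla\Lambda(\theta)=v$.

There are only polynomially many possible values of $X$. So there is a set of histories of measure at least $\exp(mT\operatorname{ent}_m(v)-o(T))$, all with the same initial arrangement and the same $X=Tv+o(T)$. They all lift to reduced words for one periodic permutation $y$. For large $T$, each particle takes part in at most $3MT$ swaps.

*Fixing a seam.* In each history some bond carries at most $2MT$ swaps. By the pigeonhole principle we can fix this bond, which we call the seam. We can also fix the number $s\le2MT$ of swaps on it, and the pairs of species that they exchange. The times of these swaps range over a simplex of volume $T^s/s!\le e^T$, so we can fix those times too. The swaps off the seam then range over a set of measure
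$$A\ge\exp\big(mT\operatorname{ent}_m(v)-C_MT\log m\big).$$

*Gluing.* Cut the ring at the seam and tile $\mathbb Z$ with copies of it. In each copy choose the swaps off the seam independently from this set. At each of the $s$ fixed times, insert a pause of length $1/m$, during which every seam is swapped once at an arbitrary time. The total duration is $T'=T+s/m$.

Each copy exports and imports the prescribed species. So every swap is an allowed one, and particles of the same species keep their order. The flux of each species through each seam is the prescribed one, so the resulting permutation is again $y$.

*Restricting.* Fix a large $K$ and put $n=m\lceil KT/m\rceil$. Keep only the swaps inside $n/m$ consecutive copies. This gives a set of timed words on $n$ sites, of measure at least $(Am^{-s})^{n/m}$.

Let $B$ be the interval of particles that start more than $3MT$ from both ends. They never reach the ends, so they still move as they do under $y$. Each word therefore contains a reduced word for $y_B$. It has at most $C_MT^2$ further swaps, because each of these involves one of $O(MT)$ particles outside $B$. By Lemma 2.1(iv),
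$$Z_{T'}(y_B)\ge(Am^{-s})^{n/m}\exp\big(-nT'\omega(C_M/K)\big).$$
Replacing $T'$ by $T$ on the left costs a factor of at most $\exp(C_MnT/m)$. As $T\to\infty$ we have $y_B\to\pi_{\mu_v,K-6M}$. Take logarithms, divide by $nT$, and let $T\to\infty$ and then $K\to\infty$. ∎

It remains to turn solutions of (3.2) into smooth solutions of (3.3). Identify functions on $\mathcal T$ with $O(4)\times O(4)$-invariant functions on the unit ball of $\mathbb R^4\times\mathbb R^4$, through
$$\alpha=|x|^2,\qquad\beta=|y|^2.$$
Smoothness has the same meaning in both pictures. The operators $4L_1$ and $4L_2$ become the Laplacians in $x$ and in $y$. Lebesgue measure becomes $\pi^4\alpha\beta\,d\alpha\,d\beta$, and the diagonal becomes the unit sphere.

**Lemma 4.4.** *$\phi^-(\mu)\ge\operatorname{ent}(\mu)$.*

*Proof.* Assume that $\mu$ is centred, and write $\nu=\nu_\mu$. Fix a small $\epsilon>0$ and put $c=1-\epsilon$. Let $k$ be a smooth radial probability density on $\mathbb R^8$, supported in the ball of radius $\epsilon/2$. For $z$ in the closed unit ball, let $k_z$ be the $O(4)\times O(4)$-average of $k(cz-\cdot)$. Define weights on the lattice points by
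$$p_z(\alpha,\beta)=\pi^4m^{-2}\alpha\beta\,k_z(\alpha,\beta).$$
They vanish near the diagonal, and their sum tends to $1$ uniformly in $z$ as $m\to\infty$.

*Step 1: choice of speeds.* Start the chain generated by $L^m$ from the measure $\lambda_m=\int p_z\,\nu(dz)$, and let $\nu_m'$ be its exit measure on the diagonal. Let $b_m$ be the probability measure on the diagonal with weights proportional to $ab$. Put
$$\nu_m=\nu_m'+\epsilon b_m.$$
Then $\nu_m=\nu_v$ for a unique strictly decreasing $v=v^m$ with sum $0$.

The function $1/(\alpha\beta)$ is superharmonic for $L^m$. Hence
$$v_1-v_m=\int\frac{d\nu_m}{\alpha\beta}\le\int\frac{d\lambda_m}{\alpha\beta}+C\epsilon\le C_\epsilon.\tag{4.3}$$

The chain starts within $C\epsilon$ of the diagonal, and $\alpha+\beta$ has drift $4$. So the expected exit time is at most $C\epsilon$. The coordinate $\alpha$ has drift $2$ and variance rate $2\alpha$, so its mean square displacement before the exit is at most $C\epsilon$. Thus $\nu_m\to\nu$ weakly on $[0,1]$, as $m\to\infty$ and then $\epsilon\to0$.

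The centred quantile function of $\mu$ is the $\nu(d\rho)$-integral of the step functions
$$\frac{\mathbf 1_{(0,\rho)}-\rho}{\rho(1-\rho)}.$$
These have $L^1$ norm $2$ and depend continuously on $\rho\in(0,1)$. Since $\nu$ has no mass at $0$ or $1$, we get $\mu_{v^m}\to\mu$ in $W_1$ in the same double limit.

*Step 2: compactness.* Let $g_m$ be the minimizer in (3.5) for $v^m$. Then $g_m(o)=\log|\nu_m|\to\log(|\nu|+\epsilon)$. Comparison with $g=0$ gives $\int g_m\,d\nu_m\ge-1$. Lemma 3.3(iii) and (4.3) give $\int g_m^+\,d\nu_m\le C_\epsilon$. Therefore $\int g_m\,db_m\ge-C_\epsilon$.

By Lemma 3.3(ii), every level average of $g_m$ is at least $-C_\epsilon$. Using Lemma 3.3(iii) again,
$$\sum m^{-2}\alpha\beta\,|g_m|\le C_\epsilon.$$
So along a subsequence, the functions $G_m(z)=\sum p_z\,g_m$ converge with all their derivatives to a smooth invariant function $G$.

*Step 3: $G$ satisfies (3.3).* Applying $L_i$ to $k_z$ in the variable $z$ is the same as applying $c^2L_i$ in the other variable. By the symmetry of $L_i^m$ and the bound in Step 2,
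$$S_i:=\sum p_z\,L_i^mg_m\longrightarrow c^{-2}L_iG(z).$$
Let $z=(x,y)$, with both $x$ and $y$ nonzero. The function $|y|^{-2}$ is superharmonic on $\mathbb R^8$, and $k$ is radial. Therefore
$$Q_1:=\sum\frac{p_z(\alpha,\beta)}\beta\longrightarrow\int k(cz-z')\,|y'|^{-2}\,dz'\le\frac1{c^2|y|^2}.$$
Define $Q_2$ in the same way, with $\alpha$ in place of $\beta$.

The function $(q,s)\mapsto\mathcal E(1/q,s)=q(e^{s/q}-1)$ is convex, homogeneous of degree one, and nonincreasing in $q$. Summing (3.2) against $p_z$ and using the first two properties gives
$$\mathcal E(1/Q_1,S_1)+\mathcal E(1/Q_2,S_2)\le0.$$
Pass to the limit and use the third property. Since $\mathcal E(c^2\beta,c^{-2}s)=c^{-2}\mathcal E(\beta,s)$, we obtain
$$\mathcal E(|y|^2,L_1G)+\mathcal E(|x|^2,L_2G)\le0.$$
By continuity this holds on the whole ball.

*Step 4: conclusion.* The value $G_m(0)$ is a combination of level averages of $g_m$, with nonnegative weights whose sum tends to $1$. So $G(0)\le\lim g_m(o)$. Lemma 3.3(ii) also gives
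$$\int g_m\,d\nu_m\le\int g_m\,d\lambda_m+\epsilon g_m(o)=\int G_m\,d\nu+\epsilon g_m(o).$$
By (3.5), (3.4) and Step 3, along the subsequence,
$$\liminf\operatorname{ent}_m(v^m)\ge e^{G(0)}-\int(\kappa+G)\,d\nu-o_\epsilon(1)\ge\operatorname{ent}(\mu)-o_\epsilon(1).$$
By (4.3) and Lemma 4.3, the same lower bound holds for $\liminf\phi^-(\mu_{v^m})$. Let $\epsilon\to0$. Step 1 and the upper semicontinuity in Lemma 2.4 complete the proof. ∎

## 5 Large deviations

Let $P\in\mathcal X$ have uniform marginals, and put $\epsilon=2^{-J}$. Let $\pi_j$ be the law of $(Y(j\epsilon),Y((j+1)\epsilon))$, and set
$$A_J^\pm(P)=\sum_{j<2^J}\Phi^\pm(\pi_j,\epsilon).$$
Let $V_J(t)$ be the slope of $Y$ across the dyadic interval of length $\epsilon$ that contains $t$. These slopes form a martingale under $P\otimes dt$.

**Proposition 5.1.** *If $P$ is a flow, then $A_J^\pm(P)\to\operatorname{Ent}(P)$ as $J\to\infty$.*

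*Proof.* Fix $K$. Apply Lemma 2.3 with $T=\epsilon n$ to permutations converging to each $\pi_j$. This cuts $[0,1]$ into blocks of length $K\epsilon$. Since $\omega$ is concave, the total error is at most
$$\omega\Big(C\,\mathbb E\!\int\chi_K(|V_J|)\,dt\Big)+C\,\mathbb E\!\int\tilde\chi_K(|V_J|)\,dt.$$
The variables $\psi(|V_J|)$ are uniformly integrable, so this tends to $0$ as $K\to\infty$, uniformly in $J$.

We next identify the blocks. Fix a time $t$ at which $Y$ is almost surely differentiable; almost every $t$ has this property. Let $t_J=t-\tau\epsilon$ be the left endpoint of its dyadic interval. For a compactly supported Lipschitz function $F$ on $\mathbb R^2$, we claim that
$$\frac1\epsilon\,\mathbb EF\Big(\frac{Y(t_J)-x}\epsilon,V_J(t)\Big)\longrightarrow\iint F(u,v)\,du\,\mu_{t,x}(dv)\quad\text{in }L^1(dx).\tag{5.1}$$

Replacing $(Y(t_J),V_J(t))$ by $(Y(t)-\tau\epsilon Y'(t),Y'(t))$ changes the left side by $o(1)$ in $L^1(dx)$. It turns that side into
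$$\iint F(u-\tau v,v)\,\mu_{t,x+\epsilon u}(dv)\,du.$$
By continuity of translations in $L^1$, we may replace $x+\epsilon u$ by $x$. The shift $\tau v$ then integrates out, which proves (5.1).

Since $Y(t_J)$ is uniform, (5.1) implies that the permuton of the block containing $x$ converges to $\pi_{\mu_{t,x},K}$. This convergence holds in measure in $(t,x)$, uniformly in the position of the grid. For fixed $K$, the function $K\Phi^\pm(\cdot,1/K)$ is bounded and continuous. So the total contribution of the blocks tends to
$$\iint\phi_K^\pm(\mu_{t,x})\,dx\,dt.$$
As $K\to\infty$ this tends to $\operatorname{Ent}(P)$, by (2.1), Theorem 4.1 and dominated convergence. Hence $\limsup A_J^+\le\operatorname{Ent}(P)\le\liminf A_J^-$. ∎

*Proof of Theorems 1.1 and 1.2.* Let $w_n\to\pi$. For $O\subset\mathcal X$, let $Z_n(O)$ be the measure of the timed reduced words of $w_n$, of duration $n$, whose rescaled empirical measure lies in $O$. Put $\operatorname{Ent}(P)=-\infty$ unless $P$ is a flow with endpoint law $\pi$. We first show that for every $P\in\mathcal X$,
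$$\inf_{O\ni P}\ \limsup_{n\to\infty}\ n^{-2}\log Z_n(O)\le\operatorname{Ent}(P),\tag{5.2}$$
where $O$ ranges over open sets.

Every limit of these empirical measures has uniform marginals and endpoint law $\pi$, and has no double crossings at dyadic times. If $P$ lacks one of these properties, then some neighbourhood of $P$ has measure $0$ for large $n$.

Otherwise, split each word at the multiples of $\epsilon n$. There are at most $(n!)^{2^J}$ choices for the intermediate permutations. By Lemmas 2.1(i) and 2.2, the left side of (5.2) is at most $A_J^+(P)$ for every $J$.

If $\sup_J\mathbb E\int\psi(|V_J|)\,dt=\infty$, then $\inf_JA_J^+(P)=-\infty$ by Lemma 2.1(iii). If the supremum is finite, then the martingale $V_J$ is uniformly integrable. In that case the paths extend to absolutely continuous functions, $P$ is a flow, and Proposition 5.1 gives (5.2).

For the lower bound, let $P$ be a flow with endpoint law $\pi$. Sample $n$ independent paths from $P$ and rank them at the times $j\epsilon$. Let $u_j$ be the permutation that takes one ranking to the next. Almost surely $u_j\to\pi_j$. The product $w_n'=u_0u_1\cdots$ is reduced, since each pair of paths changes order at most once, and $w_n'\to\pi$. Concatenating timed words for the $u_j$ gives
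$$\liminf_{n\to\infty}n^{-2}\log Z_n(w_n')\ge A_J^-(P).\tag{5.3}$$

By Lemma 2.2 we may replace $w_n'$ by $w_n$ in (5.3). Letting $J\to\infty$ gives the lower bound in Theorem 1.2. By compactness, some $P\in\mathcal X$ makes the left side of (5.2) equal to $\limsup n^{-2}\log Z_n(w_n)$. This gives the upper bound, and shows that the maximum is attained.

Now let $w_n$ be the reverse permutation. Then $w_n'=w_n$ exactly. For $J$ and then $n$ large, all the concatenated words lie in any given neighbourhood $O$ of $P$. So $\liminf n^{-2}\log Z_n(O)\ge\operatorname{Ent}(P)$. On a compact space, this local bound and (5.2) imply the large deviation principle [DZ, Theorem 4.1.11]. The normalizing constant comes from (1.1):
$$n^{-2}\log Z_n(w_n)\longrightarrow-\int_0^1(1-y)\log(2y)\,dy=\tfrac34-\tfrac12\log2.\qquad∎$$

## 6 Solids of revolution and explicit values

*Proof of Theorem 1.3.* We construct $f\in\mathcal F$ with equality in (1.2). Use the parabolic coordinates
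$$p=\tfrac12(|x|-x_3),\qquad q=\tfrac12(|x|+x_3).$$
Then $|x|=p+q$, and the distance $r$ to the axis satisfies $r^2=4pq$. The solid becomes a curvilinear triangle in the positive quadrant. The function $H$ is smooth in $(p,q)$ and satisfies $(pH_p)_p+(qH_q)_q=0$. So there is a smooth function $\Psi$, vanishing on both axes, with $\Psi_p=qH_q$ and $\Psi_q=-pH_p$. Put
$$\alpha=pH+\Psi,\qquad\beta=qH-\Psi .$$
The Jacobian matrix of this map is
$$\begin{pmatrix}A&pB\\-qB&A\end{pmatrix},\qquad A=H+x\cdot\nabla H,\quad B=H_q-H_p.\tag{6.1}$$

Let $\mathsf G=1/|x|-H$, which is $4\pi$ times the Green function of $\Omega$. The function $A$ is harmonic and equals $-x\cdot\nabla\mathsf G$ on $\partial\Omega$. This is positive by Hopf's lemma. So $A>0$ everywhere, and the determinant $A^2+pqB^2$ is positive.

The map sends each axis monotonically into the corresponding axis. On $\partial\Omega$ we have $\alpha+\beta=|x|H=1$. The fluxes of $-\nabla(1/|x|)$ and $\nabla H$ through a northern cap are $4\pi p/(p+q)$ and $4\pi\Psi$, evaluated on its boundary circle. So on $\partial\Omega$, the coordinate $\alpha$ is the harmonic measure of that cap.

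Thus the map has positive Jacobian and takes the boundary homeomorphically onto $\partial\mathcal T$. It is therefore a diffeomorphism onto $\mathcal T$. Define
$$f(\alpha,\beta)=\int_0^\alpha\!\!\int_0^\beta\log H .$$
Inverting (6.1) gives
$$\partial_\beta\log\frac p{p+q}=-\partial_\alpha\log(p+q),\qquad\partial_\alpha\log\frac q{p+q}=-\partial_\beta\log(p+q).$$
Since $H=(\alpha+\beta)/(p+q)$, it follows that
$$f_{\alpha\alpha}=\log\frac{pH}\alpha,\qquad f_{\beta\beta}=\log\frac{qH}\beta.$$
Indeed, the two sides of the first identity have the same $\beta$-derivative, and both vanish at $\beta=0$. The second identity is symmetric. Hence equality holds in (1.2), and $e^{f_{\alpha\beta}(0,0)}=H(0)$.

The function $\Theta(\rho)=(f_0+f)(\rho,1-\rho)$ vanishes at $0$ and $1$, and
$$\Theta''=\log\frac p{p+q}+\log\frac q{p+q}+2\log(p+q)=\log\frac{r(\rho)^2}4.$$
Two integrations by parts give $\int\Theta(\rho(y))\,dy=-\int_0^1\Theta''j_\mu\,d\rho$. Inserting $f$ into (1.3) proves the inequality.

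For equality, write $f=\alpha\beta g$ and work in $\mathbb R^8$ as in Section 4. The operator
$$\mathcal L=e^{\beta L_1g}L_1+e^{\alpha L_2g}L_2$$
is uniformly elliptic with smooth coefficients. Let $\nu$ be $e^{g(0)}$ times its harmonic measure from $0$. This measure has a bounded density on the sphere, so $\nu=\nu_\mu$ for a compactly supported $\mu$.

If $g'$ satisfies (3.3), then $\mathcal L(g'-g)\le0$ by the convexity of $\mathcal E$ in its second argument. Therefore
$$e^{g'(0)}-e^{g(0)}\ge e^{g(0)}(g'-g)(0)\ge\int(g'-g)\,d\nu.$$
So $g$ attains the infimum in (3.4) for this $\mu$. ∎

*Proof of Corollary 1.4.* (i) Here $\nu_\mu=6\gamma\rho(1-\rho)\,d\rho$, which is $\gamma$ times the uniform probability measure on the sphere. Every $g$ satisfying (3.3) is superharmonic, so $\int g\,d\nu_\mu\le\gamma g(0)$. Equality holds for constants. Since $\int\kappa\,d\nu_\mu=5\gamma/6$,
$$\operatorname{ent}(\mu)=\min_c\,(e^c-\gamma c)-\tfrac56\gamma=\gamma\big(\tfrac16-\log\gamma\big).$$

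(ii) Adding constants to $g$ in (3.4) shows that $\operatorname{ent}(\mu)=\gamma(c-\log\gamma)$ for all arcsine laws, with a single constant $c$. By Theorems 1 and 2 of [D], $P_n$ converges in probability to the Archimedean flow. So $I$ vanishes at that flow.

Its local speed laws are arcsine, with $\gamma(x)=\frac4\pi\sqrt{x(1-x)}$. We have $\int\gamma\,dx=\frac12$ and $\int\gamma\log\gamma\,dx=\frac14-\frac12\log\pi$. Theorem 1.1 then gives $c=2-\log2\pi$.

(iii) Let $(X,Z)$ be uniform in the unit disk, and let $F$ be the distribution function of $X$. Then $Y(t)=F(X\cos\pi t+Z\sin\pi t)$. At position $F(u)$, the speed is uniform on $[-2(1-u^2),2(1-u^2)]$, so $\gamma=\frac23(1-u^2)$. By part (i),
$$\operatorname{Ent}(P)=\int_{-1}^1\gamma\big(\tfrac16-\log\gamma\big)\,\tfrac2\pi\sqrt{1-u^2}\,du=\tfrac12(\log6-1).$$
Theorem 1.1 gives the stated value of $I(P)$. ∎

**Remark 6.1.** Let $\Omega$ be $\mathbb R^3$ with the set $\{x_3=0,\ |x|\ge1\}$ removed. This solid lies outside the hypotheses of Theorem 1.3, but it gives an independent check. Its inverted complement is the unit disk, so $H(0)=2/\pi$ and $r(\rho)=1/\sin\pi\rho$.

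The arcsine law with $\gamma=2/\pi$ has $j_\mu(\rho)=\frac12\sin\pi\rho$. The right side of Theorem 1.3 then equals $\frac2\pi(2-\log4)$. This is the value in Corollary 1.4(ii), which we obtained from Stanley's formula and the sine curve theorem.

## 7 Open problems

The surface tension is concave in $\nu_\mu$, by (3.4). However, flows do not form a convex set, because a mixture of two flows can have double crossings. So concavity does not give uniqueness directly.

**Conjecture 7.1.** For every permuton $\pi$, the maximizer in Theorem 1.2 is unique.

Section 8 of [DV] conjectures that trajectories stay within $n^{-1/2+\epsilon}$ of sine curves. A smooth deviation of size $\delta$ should cost order $\delta^2n^2$ in Theorem 1.1. This suggests approaching that conjecture through the following question.

**Problem 7.2.** Does the large deviation upper bound hold with an error $n^{1+o(1)}$ in the exponent, in place of $o(n^2)$?
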